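\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}

\title{An explicit bound for the Picard number and the class group of terminal Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A Gorenstein terminal Fano threefold has Picard number at most 10, but the known effective estimate in the non-Gorenstein case runs into the thousands and depends on the Cartier index. We prove that the divisor class group of every terminal Fano threefold has rank at most 83. In particular, its Picard number is at most 83. The proof rebuilds the threefold by extracting one divisor at a time, and counts the steps by means of anticanonical sections and divisors of discrepancy less than one.
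\end{abstract}

\section{Introduction}

Let $X$ be a terminal Fano threefold, i.e.\ a complex projective threefold with terminal singularities and ample anticanonical divisor. If $X$ is smooth, then $\rho(X)\leq 10$ by the classification of Mori and Mukai \cite{MM}. This remains true if $X$ is Gorenstein, by smoothing (\cite{Na}, \cite{JR}; see \cite{DN} for an approach based on \cite{Cas}, and \cite{Kal} for bounds on class groups).

In the non-Gorenstein case, the problem of estimating $\rho(X)$ goes back to V.~V.~Nikulin \cite{Ni}. He proves $\rho(X)\leq 7$ when $X$ is $\QQ$-factorial and has neither a small extremal ray nor a contraction onto a curve or a surface. Some universal bound exists by the boundedness theorem of \cite{KMMT}. Recently H.~Liu \cite{Liu} obtained an effective estimate for $\epsilon$-lc Fano threefolds, which in the terminal case reads
$$
\rho(X)\leq \bigl(144r^{2}(6r-1)+6r\bigr)\,c_{1}(X)\cdot c_{2}(X)-2,
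$$
where $r$ is the Cartier index of $K_{X}$. The right hand side always exceeds 3000, and it equals 142828 when $X$ has a single singular point, of type $\frac12(1,1,1)$.

We give an absolute bound with two digits, which holds for the whole group $\Cl(X)$ of Weil divisor classes:

\begin{theo}\label{main}
Let $X$ be a terminal Fano threefold, not necessarily Gorenstein or $\QQ$-factorial. Then
$$
\rho(X)\leq \rk\Cl(X)\leq 83-h^{0}(X,-K_{X}).
$$
\end{theo}

\noindent{\it Remark.} We do not determine the optimal constants, and we do not expect 83 to be sharp. The Picard number 10 is attained by the product of $\PP^{1}$ and a del Pezzo surface of degree 1. The class group of the Burkhardt quartic has rank 16 (see \cite{Kal}). For class groups of non-Gorenstein terminal Fano threefolds we know of no earlier explicit bound. Note that $|-K_{X}|$ may be empty, so one cannot argue by restriction to a K3 surface.

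\

By a {\it small weak Fano threefold} we mean a projective $\QQ$-factorial terminal threefold whose anticanonical divisor is nef and big, and whose anticanonical morphism contracts no divisor. A {\it birational contraction} is a birational map whose inverse contracts no divisor. For a projective terminal threefold $V$, let $\DD(V)$ be the set of exceptional divisors $D$ over $V$ with discrepancy $a(D,V)<1$, and put
$$
d(V):=\#\DD(V),\qquad h(V):=h^{0}(V,-K_{V}).
$$
The number $d(V)$ is the difficulty, introduced by Shokurov \cite{Sh}. We shall deduce Theorem \ref{main} from three statements on these invariants:

\begin{theo}\label{ABC}
Let $X$ be a small weak Fano threefold.
\begin{itemize}
\item[{\rm (A)}] There is a birational contraction $X\dashrightarrow Y$ to a small weak Fano threefold with $\rho(Y)+h(Y)\leq 37$.
\item[{\rm (B)}] Any birational contraction $X\dashrightarrow Y$ to a small weak Fano threefold factors into birational contractions $X\dashrightarrow Z\dashrightarrow Y$, where $Z$ is a small weak Fano threefold such that
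$$
\rho(X)\leq \rho(Z)+d(Z),\qquad
\rho(Z)+h(Z)-d(Z)\leq \rho(Y)+h(Y)-d(Y).
$$
\item[{\rm (C)}] We have $d(X)\leq 23$.
\end{itemize}
\end{theo}

Indeed, a small $\QQ$-factorialization of a terminal Fano threefold is a small weak Fano threefold $X$, and $\rho(X)$ is the rank of the class group. Anticanonical sections push forward under birational contractions, so $h(X)\leq h(Z)$. Applying (C) to $Z$, we obtain
$$
\rho(X)+h(X)\leq \rho(Y)+h(Y)+2d(Z)\leq 37+46=83.
$$

\noindent{\it Remark.} Following the growth of $h$, or of the degree, along a minimal model program is a familiar method (see \cite{Al}, \cite{Kal}, \cite{Pr}). Without the Gorenstein condition $h$ can remain constant when a divisor is contracted, and flips can lower $d$. For this reason we proceed in the opposite direction, choose the order of the divisors, and return to a weak Fano threefold after each step.

\section{Preliminaries}

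Divisors over birational varieties are identified when they define the same valuation. A divisor lying on $V$ has discrepancy $0$ over $V$. We abbreviate ``small $\QQ$-factorial modification'' to SQM.

\begin{lem}\label{neg}
Let $X$ be a small weak Fano threefold, and let $\varphi:X\dashrightarrow V$ be a birational contraction to a normal projective variety with $K_{V}$ $\QQ$-Cartier.
\begin{enumerate}
\item We have $a(D,X)\leq a(D,V)$ for every divisor $D$. The inequality is strict if $D$ is a divisor on $X$ contracted by $\varphi$, or if the center of $D$ on $V$ is a curve $\Gamma$ with $K_{V}\cdot\Gamma>0$.
\item $V$ is terminal.
\item If $-K_{V}$ is nef and $\varphi$ contracts a divisor, then $(-K_{X})^{3}<(-K_{V})^{3}$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a common resolution $p:U\to X$, $q:U\to V$ on which $D$ appears, and put $G:=p^{*}K_{X}-q^{*}K_{V}$. The coefficient of $D$ in $G$ is $a(D,V)-a(D,X)$. Since $G$ is $q$-exceptional and $-G$ is $q$-nef, we have $G\geq 0$ by the negativity lemma (\cite{KM} Lemma 3.39).

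If $D$ lies on $X$ and is contracted by $\varphi$, then through a general point of $D$ there is a curve $C\subset D$ contracted by $q$. It satisfies $K_{X}\cdot p_{*}C<0$, because $X$ has only finitely many $K_{X}$-trivial curves. If $q(D)=\Gamma$ with $K_{V}\cdot\Gamma>0$, then through a general point of $D$ there is a curve $C\subset D$ dominating $\Gamma$. In both cases $G\cdot C<0$, so $D$ is a component of $G$. This proves 1. An exceptional divisor over $V$ is either exceptional over $X$ or contracted by $\varphi$, whence 2.

For 3, put $A:=-p^{*}K_{X}$ and $B:=-q^{*}K_{V}=A+G$. Both are nef, so
$$
B^{3}-A^{3}=G\cdot(A^{2}+A\cdot B+B^{2})\geq G\cdot A^{2}.
$$
The last number is positive, since $G$ contains the strict transform of a divisor $E\subset X$, and $(-K_{X})^{2}\cdot E>0$.
\end{proof}

\begin{lem}\label{model}
In the situation of Lemma \ref{neg}, assume that $V$ is $\QQ$-factorial.
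\begin{enumerate}
\item $V$ is a Mori dream space, and some SQM of $V$ is a small weak Fano threefold.
\item For any prime divisor $E\subset X$ contracted by $\varphi$, there is a projective birational morphism $W\to V$ with exceptional locus $E$, such that $W$ is $\QQ$-factorial and terminal.
\end{enumerate}
\end{lem}
\begin{proof}
Let $m$ be large and divisible, and let $m\Delta$ be a general member of $|-mK_{X}|$. Since $K_{X}+\Delta\sim_{\QQ}0$, the pairs $(X,\Delta)$ and $(V,\varphi_{*}\Delta)$ have the same discrepancies. Hence the latter is klt with big boundary, and $V$ is of Fano type. By \cite{BCHM} Corollary 1.3.2, $V$ is a Mori dream space. The divisor $-K_{V}$ is big and movable, so it is semiample on some SQM $V'$ (see \cite{HK}). Both $V'$ and its anticanonical model are terminal by Lemma \ref{neg}. Hence the crepant morphism between them contracts no divisor.

The divisor $E$ has discrepancy $0$ with respect to $(V,\varphi_{*}\Delta)$. By \cite{BCHM} Corollary 1.4.3, there is a projective birational morphism $W\to V$, with $W$ $\QQ$-factorial, whose only exceptional divisor is $E$. Its exceptional locus is $E$ because $V$ is $\QQ$-factorial. Since $X\dashrightarrow W$ is a birational contraction, $W$ is terminal.
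\end{proof}

We turn to the local theory (\cite{Mo}, \cite{Re}; see also \cite{CH} \S 2.1). A terminal threefold point $P$ of index $r\geq 2$ is analytically the quotient of a hypersurface $(\Phi=0)\subset\CC^{4}$ by a cyclic group of order $r$, acting diagonally on coordinates $x,y,z,u$. It has a basket of quotient points $\frac{1}{r_{i}}(1,-1,b_{i})$. A general anticanonical divisor of the germ has a Du Val singularity, whose Milnor number we denote by $\mu(P)$. The possibilities are listed below; we omit the equations that we do not use.

\begin{center}
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l|l|l}
type & $\Phi$ & action & indices $r_{i}$ & Du Val\\ \hline
$cA/r$ & $xy+f(z^{r},u)$ & $\frac1r(b,-b,1,0)$ & $k\times r$ & $A_{kr-1}$\\
$cAx/2$ & $x^{2}+y^{2}+f(z,u)$ & $\frac12(0,1,1,1)$ & $2,2$ & $D_{n}$\\
$cAx/4$ & $x^{2}+y^{2}+f(z,u)$ & $\frac14(1,3,1,2)$ & $4,\ (k-1)\times 2$ & $D_{2k+1}$\\
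$cD/2$ & & & $k\times 2$ & $D_{2k}$\\
$cD/3$ & $u^{2}+x^{3}+c(y,z)+g$ & $\frac13(1,2,2,0)$ & $3,3$ & $E_{6}$\\
$cE/2$ & & & $2,2,2$ & $E_{7}$
\end{tabular}
\end{center}

\noindent Here $k\times r$ means $k$ copies of $r$. For $cA/r$, the integer $b$ is prime to $r$, and $k=\ord f(0,u)$; the case $k=1$ gives the quotient points. For $cAx/4$ we have $k\geq 2$. For $cD/3$, $c$ is a nonzero cubic form and $g=g(x,y,z)$ has order at least 4. For $cAx/2$, the number $n$ is not bounded by the basket. We write $N\subset\QQ^{4}$ for the lattice generated by $\ZZ^{4}$ and the vector in the third column.

We use the following two facts.
\begin{itemize}
\item[(T1)] If $E$ is a $\QQ$-Cartier Weil divisor, then $rE$ is Cartier at $P$ (\cite{Ka} \S 5).
\item[(T2)] There is a projective birational morphism from a terminal threefold $V_{1}$ to the germ at $P$, whose exceptional locus is a prime divisor $G$ over $P$ of discrepancy $1/r$ (\cite{H1}, \cite{H2}). The strict transform of a general anticanonical divisor is anticanonical on $V_{1}$, and is a nontrivial crepant partial resolution of the Du Val point. Consequently
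$$
\sum_{Q}\mu(Q)\leq \mu(P)-1,
$$
where $Q$ runs over the non-Gorenstein points of $V_{1}$. These points correspond to distinct connected components of a subdiagram of the Dynkin diagram (\cite{CH} Lemmas 2.7, 2.8 and Theorem 2.9).
\end{itemize}

The next lemma is a special case of a result of Shokurov. We include the verification.

\begin{lem}\label{top}
Over a terminal threefold point $P$ of index $r\geq 2$ there is a divisor of discrepancy $(r-1)/r$.
\end{lem}
\begin{proof}
For $r=2$ this is contained in (T2). Let $w\in N$ be a primitive vector with positive entries, such that the $w$-initial form of $\Phi$ is reduced and is not a monomial. The strict transform under the $w$-weighted blow-up then meets the open orbit of the exceptional toric divisor in a nonempty reduced surface. By adjunction, each component of this surface has discrepancy $w(xyzu)-w(\Phi)-1$.

For $cA/r$, put $w(z)=(r-1)/r$ and $w(u)=1$. Then $m:=w(f)$ is a positive integer. Choose $w(x)\in(0,1)$ congruent to $-b/r$, and put $w(y)=m-w(x)$. For $cAx/4$, put $w(z)=3/4$, $w(u)=1/2$ and $m:=w(f)\in\frac12+\ZZ$. Give $x$ and $y$ the weights $m/2$ and $(m+1)/2$, in the order for which $w\in N$. For $cD/3$, take $w=\frac13(4,2,2,3)$.

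In each case $w$ is primitive, because $w(u)$ is the least positive last coordinate of a vector of $N$. The initial forms are, respectively, $xy+f_{m}$, one of $x^{2}+f_{m}$ and $y^{2}+f_{m}$, and $u^{2}+c(y,z)$. The formula above gives the discrepancy $(r-1)/r$.
\end{proof}

Let $V$ be a projective terminal threefold with $-K_{V}$ nef and big. Reid's Riemann--Roch formula \cite{Re} and Kawamata--Viehweg vanishing give
\begin{equation}\label{RR}
h(V)=\frac12(-K_{V})^{3}+3-\sum_{i}\frac{b_{i}(r_{i}-b_{i})}{2r_{i}},
\end{equation}
the sum being taken over the baskets of all points of $V$. Since $-K_{V}\cdot c_{2}(V)\geq 0$ by \cite{KMMT}, we also have
\begin{equation}\label{24}
\sum_{i}\Bigl(r_{i}-\frac{1}{r_{i}}\Bigr)=24+K_{V}\cdot c_{2}(V)\leq 24.
\end{equation}
Finally, we need a degree bound in Picard number at most 2. The case of Picard number 1 is due to Namikawa \cite{Na} and Prokhorov \cite{Pr}.

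\begin{theo}[Lai and Lee \cite{LL}]\label{ll}
Let $V$ be a projective $\QQ$-factorial terminal threefold with $-K_{V}$ nef and big and $\rho(V)\leq 2$. Then $(-K_{V})^{3}\leq 64$, unless $V\simeq\PP(\OO_{\PP^{2}}\oplus\OO_{\PP^{2}}(3))$.
\end{theo}

\section{Proof of Theorem \ref{ABC}}

The three statements are proved independently of one another.

\subsection{Proof of (A)}

By Lemma \ref{model} and induction on the Picard number, there is a birational contraction $X\dashrightarrow Y$ to a small weak Fano threefold with the following property: no birational contraction from $Y$ to a projective $\QQ$-factorial variety contracts a divisor.

Suppose first that $\rho(Y)\leq 2$. The anticanonical morphism of the exception in Theorem \ref{ll} contracts a divisor. Hence $(-K_{Y})^{3}\leq 64$, and (\ref{RR}) gives $h(Y)\leq 35$, as required.

From now on, let $\rho(Y)\geq 3$. On the Mori dream space $Y$ we can run a minimal model program for any divisor \cite{HK}, and all its birational steps are small. In particular, every effective divisor on $Y$ has a multiple whose linear system has no fixed component. The program for $K_{Y}$ ends with an SQM $Y'$ and a Mori fiber space $\pi:Y'\to S$. Since $\rho(S)=\rho(Y)-1\geq 2$, the base $S$ is a $\QQ$-factorial surface.

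\begin{claim}
We have $\rho(Y)=3$, and there is a fibration $S\to\PP^{1}$.
\end{claim}
\begin{proof}
For any irreducible curve $C\subset S$, a multiple of $\pi^{*}C$ moves. Hence so does a multiple of $C$, and $C$ is nef. It follows that the nef cone and the pseudo-effective cone of $S$ both coincide with the closure of the positive cone. The nef cone is polyhedral, being a face of that of $Y'$. By the Hodge index theorem, $\rho(S)=2$.

A boundary ray of the nef cone is semiample and has self-intersection $0$. It defines a fibration onto a curve, which is rational because $H^{1}(Y',\OO_{Y'})=0$.
\end{proof}

Let $F$ be a general fiber of $Y'\to\PP^{1}$. It is a smooth surface in the smooth locus of $Y'$. The stable base locus of $-K_{Y'}$ has dimension at most 1, so it meets $F$ in a finite set. Hence $-K_{F}=-K_{Y'}|_{F}$ is nef. It is also big, since $F$ is general. Therefore
$$
h^{0}(F,-K_{F})=K_{F}^{2}+1\leq 10.
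$$

\begin{claim}
We have $H^{0}(Y',-K_{Y'}-3F)=0$.
\end{claim}
\begin{proof}
The program for $-F$ ends with an SQM $Y''$ and an elementary contraction of fiber type, on whose fibers the strict transform $F''$ is ample. The base has Picard number 2, so it is a surface. Since $Y''$ is terminal by Lemma \ref{neg}, a general fiber $\ell$ is a smooth curve in the smooth locus of $Y''$. As $-K_{Y''}$ is big, we have $-K_{Y''}\cdot\ell>0$, and hence $-K_{Y''}\cdot\ell=2$. Moreover $F''\cdot\ell\geq 1$. Thus $-K_{Y''}-3F''$ is negative on a covering family of curves.
\end{proof}

Restricting $-K_{Y'}-jF$ to $F$ for $j=0,1,2$, we get $h(Y)\leq 30$. Hence $\rho(Y)+h(Y)\leq 33$ in this case, and (A) is proved.

\subsection{Proof of (B)}

Let $Z$ be any small weak Fano threefold with a birational contraction $X\dashrightarrow Z$. Suppose that this map contracts a prime divisor $E\subset X$ with
$$
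a:=a(E,Z)\geq 1.
$$
Let $\sigma:W\to Z$ be the extraction of $E$ given by Lemma \ref{model}, and let $Z'$ be an SQM of $W$ which is a small weak Fano threefold. Then $\rho(Z')=\rho(Z)+1$.

\begin{lem}\label{step}
We have $h(Z')-d(Z')\leq h(Z)-d(Z)-1$.
\end{lem}

To prove the lemma, note first that $h(Z')=h(W)\leq h(Z)$. Since $K_{W}=\sigma^{*}K_{Z}+aE$, every divisor $D$ satisfies
\begin{equation}\label{discr}
a(D,Z)=a(D,W)+a\cdot\ord_{D}(E).
\end{equation}
Moreover, $a(D,Z')\leq a(D,W)$ by Lemma \ref{neg} applied to $Z'\dashrightarrow W$. As $E\notin\DD(Z)$, every member of $\DD(Z)$ remains exceptional over $W$ and $Z'$. Hence
$$
\DD(Z)\subset\DD(W)\subset\DD(Z').
$$
If one of these inclusions is strict, the lemma holds. So we assume that the three sets are equal, and we show that $h(W)<h(Z)$.

\begin{claim}\label{gorW}
$W$ is Gorenstein along $E$.
\end{claim}
\begin{proof}
Suppose that $Q\in E$ has index $r\geq 2$. By Lemma \ref{top} there is a divisor $D$ over $Q$ with $a(D,W)=(r-1)/r$. By (T1) we have $\ord_{D}(E)\geq 1/r$. Since $a\geq 1$, formula (\ref{discr}) gives $a(D,Z)\geq 1$. Thus $D$ belongs to $\DD(W)$ but not to $\DD(Z)$, against our assumption.
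\end{proof}

\begin{claim}\label{basket}
$W$ and $Z$ have the same basket.
\end{claim}
\begin{proof}
Suppose that $P\in\sigma(E)$ is a non-Gorenstein point of $Z$. By Lemma \ref{top}, some $D\in\DD(Z)=\DD(W)$ has center $P$. Its center on $W$ lies in $\sigma^{-1}(P)\subset E$, so $a(D,W)$ is an integer by Claim \ref{gorW}. This contradicts $0<a(D,W)<1$. Hence all non-Gorenstein points of $W$ and of $Z$ lie in $W\setminus E\simeq Z\setminus\sigma(E)$.
\end{proof}

\begin{claim}\label{nef}
$-K_{W}$ is nef.
\end{claim}
\begin{proof}
Suppose that $K_{W}\cdot\Gamma>0$ for an irreducible curve $\Gamma$. Since $W$ is smooth at the generic point of $\Gamma$, the blow-up of $\Gamma$ defines a divisor $D$ with $a(D,W)=1$. Lemma \ref{neg} gives $a(D,Z')<1$. As $W$ and $Z'$ are isomorphic in codimension 1, $D$ is exceptional over $Z'$. Thus $D\in\DD(Z')\setminus\DD(W)$, which is again impossible.
\end{proof}

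By Claim \ref{nef}, the number $(-K_{W})^{3}$ is the volume of $-K_{W}$, so it equals $(-K_{Z'})^{3}$. It is strictly less than $(-K_{Z})^{3}$, by Lemma \ref{neg} applied to $Z'\dashrightarrow Z$. Formula (\ref{RR}) holds for both $W$ and $Z$, and the sums in it are equal by Claim \ref{basket}. We conclude that $h(W)<h(Z)$, which proves Lemma \ref{step}.

\

Now we start from $Z=Y$. As long as $X\dashrightarrow Z$ contracts a divisor of discrepancy at least 1 over $Z$, we replace $Z$ by $Z'$. Each replacement raises $\rho$ by one, so the process stops. By Lemma \ref{step}, it never increases $\rho+h-d$. For the final $Z$, each of the $\rho(X)-\rho(Z)$ divisors contracted by $X\dashrightarrow Z$ belongs to $\DD(Z)$. This gives both inequalities in (B).

\subsection{Proof of (C)}

The center of a member of $\DD(X)$ is a non-Gorenstein point. For such a point $P$, let $n(P,t)$ be the number of divisors over $P$ with discrepancy less than $t$, and put $d(P):=n(P,1)$. By (\ref{24}), it is enough to prove
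\begin{equation}\label{local}
d(P)<\sum_{i}\Bigl(r_{i}-\frac1{r_{i}}\Bigr),
\end{equation}
where the sum is over the basket of $P$. Divisors of minimal discrepancy are studied case by case in \cite{H1} and \cite{H2}. We need only upper bounds, but for all discrepancies less than 1, and we derive them directly.

\begin{claim}\label{typeA}
If $P$ is of type $cA/r$ and $0<j<r$, there are at most $k$ divisors over $P$ of discrepancy $j/r$. If $P$ is of type $cAx/r$, with $r=2$ or $4$, and $0<j<r$ is odd, there are at most two.
\end{claim}
\begin{proof}
Let $D$ have discrepancy $\alpha=j/r$. Choose a divisor $D^{\sharp}$ over the cover $(\Phi=0)$ lying above $D$. Let $e$ be its ramification index, and put $v:=\frac1e\ord_{D^{\sharp}}$. This valuation extends $\ord_{D}$, so the vector $(v(x),v(y),v(z),v(u))$ has positive entries and lies in $N$.

The form $\theta=dy\wedge dz\wedge du/\Phi_{x}$ generates the canonical sheaf of the cover, and $1+\alpha=\frac1e(1+\ord_{D^{\sharp}}\theta)$. For the types under consideration $\theta/z$ is invariant, and its order along $D$ is the integer $\alpha-v(z)$. Hence $v(z)\geq\alpha$. Moreover, $\alpha$ determines the values of all four coordinates modulo $\ZZ$.

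The form $\eta=d\log y\wedge d\log z\wedge d\log u$ has at most a simple pole along $D^{\sharp}$. Therefore
\begin{equation}\label{logform}
1+\alpha\geq v(y)+v(z)+v(u)-v(\Phi_{x}).
\end{equation}
If equality holds, then the residue of $\eta$ is nonzero. This residue is a multiple of $d\log m_{1}\wedge d\log m_{2}$, where $m_{1},m_{2}$ form a basis of the group of Laurent monomials in $y,z,u$ of value $0$. So $m_{1}$ and $m_{2}$ restrict to algebraically independent functions on $D^{\sharp}$, and $v$ is a monomial valuation on $\CC\{y,z,u\}$. The same statements hold with $x$ and $y$ interchanged.

For $cA/r$ we use $\Phi_{y}=x$. Since $v(u)$ is a positive integer, we get
$$
1+\alpha\geq v(z)+v(u)\geq \alpha+1.
$$
Thus $v$ is monomial in $x,z,u$, with $v(z)=\alpha$ and $v(u)=1$. As $y=-f/x$, the valuation is determined by $v(x)$. The monomial $u^{k}$ occurs in $f$, so $0<v(x)<v(f)\leq k$. The class of $v(x)$ modulo $\ZZ$ being fixed, there are at most $k$ choices.

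For $cAx/r$ with $j$ odd, both $v(y)-v(x)$ and $v(u)$ lie in $\frac12+\ZZ$. Applying (\ref{logform}) with the derivative in whichever of $x,y$ has the smaller value, we get
$$
1+\alpha\geq |v(y)-v(x)|+v(z)+v(u)\geq \tfrac12+\alpha+\tfrac12.
$$
So equality holds throughout. In particular $v$ is monomial in $z,u$ with weights $\alpha,\frac12$, which determines $v(f)$. The values of $x$ and $y$ are $v(f)/2$ and $(v(f)+1)/2$, in an order fixed by their classes modulo $\ZZ$. If, say, $v(x)<v(y)$, then the restriction of $v$ to $\CC\{y,z,u\}$ is a monomial valuation depending only on $\alpha$. It has at most two extensions to the double cover $(\Phi=0)$.
\end{proof}

For the remaining estimates we use the blow-up $V_{1}\supset G$ of (T2). A divisor $D\neq G$ over $P$ has strictly smaller discrepancy over $V_{1}$. If its discrepancy over $P$ is less than 1, its center on $V_{1}$ is therefore one of the non-Gorenstein points $Q$. By induction on $\mu$, this shows that $d(P)\leq\mu(P)$.

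\begin{claim}\label{half}
For every non-Gorenstein terminal point, $n(P,\frac12)\leq\mu(P)/2$.
\end{claim}
\begin{proof}
In index 2 we have $n(P,\frac12)=0$. For $cA/r$ and any positive integer $m$, Claim \ref{typeA} gives
\begin{equation}\label{cA}
n(P,1/m)\leq k(r-1)/m\leq\mu(P)/m.
\end{equation}

Let $P$ be of type $cAx/4$. The divisors to be counted have discrepancy $1/4$. Those other than $G$ have discrepancy less than $1/4$ over $V_{1}$. They are centered at points of index at least 5, which are of type $cA/r$. By (\ref{cA}) and (T2),
$$
n(P,\tfrac12)\leq 1+\frac{\mu(P)-1}{4}\leq\frac{\mu(P)}{2},
$$
where the last inequality uses $\mu(P)\geq 5$.

Let $P$ be of type $cD/3$. The divisors to be counted have discrepancy $1/3$. Those other than $G$ are centered at points of $V_{1}$ of index at least 4, for which the claim is already proved. Hence $n(P,\frac12)\leq 1+\frac52$. Being an integer, it is at most $3=\mu(P)/2$.
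\end{proof}

Applying Claim \ref{half} to the points $Q$, we obtain for every non-Gorenstein $P$:
\begin{equation}\label{leqhalf}
\#\{\text{divisors over $P$ of discrepancy}\leq\tfrac12\}
\leq 1+\sum_{Q}\frac{\mu(Q)}{2}\leq\frac{\mu(P)+1}{2}.
\end{equation}
In index 2 the left hand side is $d(P)$. Thus $d(P)\leq k$ for $cD/2$, and $d(P)\leq 4$ for $cE/2$. For $cAx/4$, there are at most $k+1$ divisors of discrepancy $1/4$ or $1/2$, and at most two of discrepancy $3/4$ by Claim \ref{typeA}.

\begin{claim}
If $P$ is of type $cD/3$, then $d(P)\leq 5$.
\end{claim}
\begin{proof}
We have $d(P)\leq 1+\sum_{Q}n(Q,\frac23)$ and $\sum_{Q}d(Q)\leq\sum_{Q}\mu(Q)\leq 5$. If some $Q$ has index at least 3, then $n(Q,\frac23)\leq d(Q)-1$ by Lemma \ref{top}, and the claim follows.

Otherwise every $Q$ has index 2. There are at most three such points, because a subdiagram of $E_{6}$ has at most three connected components. By (\ref{leqhalf}) we get $\sum_{Q}d(Q)\leq(5+3)/2=4$.
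\end{proof}

We collect the estimates and compare them with the baskets:

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|cccccc}
type & $cA/r$ & $cAx/2$ & $cAx/4$ & $cD/2$ & $cD/3$ & $cE/2$\\ \hline
bound for $d(P)$ & $k(r-1)$ & $2$ & $k+3$ & $k$ & $5$ & $4$\\
$\sum(r_{i}-1/r_{i})$ & $k(r-\frac1r)$ & $3$ & $\frac{6k+9}{4}$ & $\frac{3k}{2}$ & $\frac{16}{3}$ & $\frac92$
\end{tabular}
\end{center}

\noindent Since $k\geq 2$ for $cAx/4$, inequality (\ref{local}) holds in every case. Hence $d(X)<24$. This proves (C), and with it Theorems \ref{ABC} and \ref{main}.

\end{document}
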